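\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{define}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\pa}{\partial}

\title{Strichartz estimates with boundary sources and rough multidimensional shock fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study shock fronts of unsteady potential flow in dimension $d\geq 2$. The existence theory of Majda,
Majda--Thomann and M\'etivier requires the flow to be Lipschitz on each side of the front, hence a Sobolev
index $s>d/2+1$. We prove local existence and uniqueness for $s>11/6$ if $d=2$, and for $s>d/2+2/3$ if
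$d\geq 3$. The shock may have any strength, and the flow may be rough on both sides. The main ingredient is
a Strichartz estimate for wave equations with rough time dependent coefficients and a source carried by a
hyperplane. Up to a logarithm, it loses no more derivatives than Tataru's estimate in the whole space.
\end{abstract}
\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
On construit des fronts de choc pour les \'ecoulements potentiels en dessous du seuil $s=d/2+1$: il suffit que
$s>11/6$ si $d=2$, et $s>d/2+2/3$ si $d\geq3$. L'outil principal est une in\'egalit\'e de Strichartz pour des
ondes \`a coefficients peu r\'eguliers, avec une source port\'ee par un hyperplan.
\end{abstract}

\tableofcontents

\section{Introduction}
The velocity potential $\Phi$ of an irrotational isentropic gas satisfies
\begin{equation}\label{flow}
\left\{
\begin{array}{l}
\pa_t\rho+\operatorname{div}(\rho\nabla\Phi)=0,\\[1mm]
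\pa_t\Phi+\frac12|\nabla\Phi|^2+\mathfrak h(\rho)=0,\\[1mm]
(\Phi,\pa_t\Phi)|_{t=0}=(\Phi_0,\Phi_1),
\end{array}\right.
\qquad (t,x)\in\R^+\times\R^d,\ d\geq2 .
\end{equation}
The enthalpy $\mathfrak h$ is smooth on $\rho>0$, and $c^2=\rho\,\mathfrak h'(\rho)>0$ is the square of the sound
speed. The second equation gives $\rho$ as a function of $U=\pa\Phi=(\pa_t\Phi,\nabla\Phi)$. The first one is then
a quasilinear wave equation $\pa_\alpha F^\alpha(\pa\Phi)=0$, with $F=(\rho,\rho\nabla\Phi)$.

A shock front is a hypersurface $\Gamma$ across which $\Phi$ is continuous while $U$ jumps from $U^-$ to $U^+$.
The jump $[U]=U^+-U^-$ is conormal to $\Gamma$, so the conservation of mass reads
\begin{equation}\label{RH}
G(U^+,U^-):=[F^\alpha]\,[U_\alpha]=0\quad\text{on }\Gamma .
\end{equation}
Let $v^\pm$ be the normal velocities of the gas relative to the front, counted from the $-$ side to the $+$ side.
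We consider compressive Lax shocks:
\begin{equation}\label{Lax}
v^->c^-,\qquad 0<v^+<c^+,\qquad \rho^+>\rho^- .
\end{equation}
Our purpose is to solve this free boundary problem for data whose density and velocity are not Lipschitz.

The local theory of multidimensional shocks is due to Majda \cite{Majda}, who treated first order systems under a
uniform Kreiss--Lopatinskii condition. Second order equations such as \eqref{flow} were treated by Majda and Thomann
\cite{MT} by a partial hodograph transform. The regularity assumptions were later lowered, see M\'etivier \cite{Met}
and the book \cite{BS}. In these references the solution belongs to $H^m$ on each side of the front for an integer
$m>d/2+1$, and the data have half a derivative more. The proofs are energy methods, which control
$\|\pa U\|_{L^1_tL^\infty_x}$ by Sobolev embedding. They cannot go below $d/2+1$.

In the absence of a shock, dispersion removes this barrier. After the first results of Bahouri and Chemin \cite{BC} and
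of Tataru, quasilinear wave equations were solved by Tataru \cite{Tat3} for $U\in H^s$, $s>s_d$, where
\begin{equation}\label{sd}
s_2=\frac{11}6,\qquad s_d=\frac d2+\frac23\quad(d\geq3).
\end{equation}
This was improved, by using the geometry of the light cones of the solution, by Klainerman and Rodnianski \cite{KR}
and by Smith and Tataru \cite{ST}. See \cite{DLMS,Wang} for compressible flows with vorticity, and \cite{ABZ} for a
similar use of dispersion in the theory of water waves.

To our knowledge no result of this type is available for shocks. The known Strichartz estimates for waves on general
domains \cite{BLP,BSS} concern smooth static metrics and homogeneous Dirichlet or Neumann conditions, and rely on a
reflection across the boundary. A shock raises two further difficulties.
\begin{enumerate}
\item The linearization of \eqref{RH} is an oblique derivative condition, which couples the two sides.
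\item The gas crosses the front, so the time slices are not orthogonal to it for the acoustic metric. A reflection
would mix space and time, whereas the derivatives of the metric are only controlled in a mixed norm $L^1_tL^\infty_x$.
\end{enumerate}
We shall not reflect. The boundary condition is used only to bound all the traces in $L^2$. The solution is then
extended by zero, and becomes a wave in the whole space with a source on a hyperplane. At frequency $\lambda$ such
a source loses a factor $\lambda^{1/6}$, because of glancing rays. However, the roughness of the metric already forces
one to cut time into $\lambda^{1/3}$ intervals. If these intervals also share the $L^2$ norm of the source evenly,
then the source has size $\lambda^{-1/6}$ on each of them, which exactly compensates the glancing loss.

\paragraph{Statement of the main results}
\begin{define}\label{defsol}
A shock solution is a continuous function $\Phi$, together with a closed $C^1$ hypersurface $\Gamma$ transverse to the
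time slices, with the following properties. On each side, $\Phi$ is $C^1$ up to $\Gamma$, $\rho>0$, the second
derivatives of $\Phi$ are locally in $L^1_tL^\infty_x$ up to $\Gamma$, and \eqref{flow} holds almost everywhere. On
$\Gamma$, \eqref{RH} and \eqref{Lax} hold.
\end{define}
As for any mixed problem, the data must be \emph{compatible}: the time derivatives of order $j<s-1/2$ of $G$ along the
front, computed from the equation, vanish at $t=0$. This is made precise in \eqref{compa}. For $s<5/2$ only $j=0,1$ are
involved. We set $p_2=4$ and $p_d=2$ for $d\geq3$. Throughout the paper
\[
s>s_d,\qquad s\notin\N+1/2 .
\]

\begin{theo}\label{thcompact}
Let $\Gamma_0$ be a compact $C^1$ hypersurface which separates $\R^d$ into two open sets $\mathcal O^\pm$. Assume that:
\begin{itemize}
\item $\Phi_0$ is continuous, and on each of $\mathcal O^\pm$ the pair $(\Phi_0,\Phi_1)$ is the restriction of an element
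of $H^{s+1}_{loc}\times H^s_{loc}(\R^d)$, with positive density on $\overline{\mathcal O^\pm}$;
\item $(\Phi_1,\nabla\Phi_0)$ is constant outside a compact set;
\item \eqref{RH}, \eqref{Lax} and the compatibility conditions hold on $\Gamma_0$.
\end{itemize}
Then for some $T>0$ there is a unique shock solution on $[0,T]\times\R^d$ such that $\pa\Phi$ is constant outside a
compact set. On each side $\pa^2\Phi\in L^{p_d}_tL^\infty_x$, and $\pa\Phi\in C_tH^s_{loc}$ in local coordinates that
straighten the front. The front is a hypersurface of space-time of class $H^{s+1}$.
\end{theo}

This follows from a quantitative result near planar shocks. Up to a rotation and a Galilean transformation, a planar
shock has the form
\begin{equation}\label{planar}
\bar\Phi^\pm=\bar U_0\,t+\bar v^\pm x_d\quad\text{for }\pm x_d>0,\qquad \bar\rho^+\bar v^+=\bar\rho^-\bar v^- .
\end{equation}
We fix such a shock satisfying \eqref{Lax}, and put $\bar U^\pm=\pa\bar\Phi^\pm$. Perturbed data are described by
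functions on the whole of $\R^d$,
\begin{equation}\label{data}
\Phi_0^\pm=\bar v^\pm x_d+\phi_0^\pm,\qquad \Phi_1^\pm=\bar U_0+\phi_1^\pm .
\end{equation}
The initial front is the graph $\{\Phi_0^+=\Phi_0^-\}$. The $+$ data are used above it and the $-$ data below it.

\begin{theo}\label{thplanar}
There is $\delta>0$, and for every $M\geq1$ there is $T>0$, such that the following holds. If the data \eqref{data} are
compatible and
\begin{equation}\label{size}
\|\nabla\phi_0^\pm\|_{L^\infty}+\|\phi_1^\pm\|_{L^\infty}\leq\delta,\qquad
\|\phi_0^\pm\|_{H^{s+1}}+\|\phi_1^\pm\|_{H^s}\leq M,
\end{equation}
then there is a shock solution on $[0,T]\times\R^d$. In the coordinates \eqref{hodo}, $U=(U^+,U^-)$ satisfies
\[
U-\bar U\in C([0,T],H^s(\R^d_+)),\quad \pa U\in L^{p_d}([0,T],L^\infty),\quad
(U-\bar U)|_{y=0}\in H^s((0,T)\times\R^{d-1}).
\]
The solution is unique among those whose front is a graph and whose states are uniformly close to $\bar U^\pm$. The map
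from the data to $U-\bar U$ is continuous from $H^{s+1}\times H^s$ to $C([0,T],H^s)$.
\end{theo}

For $d=3$ the threshold thus drops from $5/2$ to $13/6$. We do not claim that $s_d$ is optimal, and we do not treat flows
with vorticity; see the appendix.

\paragraph{Plan of the article}
Section \ref{secback} collects the classical facts that we need. Section \ref{seclin} contains the trace estimate and the
Strichartz estimate, neither of which involves a boundary condition. In section \ref{secloc} we write the shock problem as
a dissipative symmetric system and prove theorem \ref{thplanar}. Theorem \ref{thcompact} is deduced in section
\ref{seccompact}.

\section{Notations and background}\label{secback}
\subsection{Notations}
Points of $\R^{1+d}$ are written $(t,x)=(t,x',y)$. Greek indices run from $0$ to $d$ and are summed when repeated. The
gradient in $(t,x)$ is $\pa$, and the gradient in $x$ is $\nabla$. We set
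\[
\R^d_+=\{y>0\},\qquad \Omega_T=[0,T]\times\overline{\R^d_+},\qquad \Sigma=\{y=0\}\subset\R^{1+d},\qquad
\Sigma_T=\Sigma\cap\Omega_T,
\]
and $\delta_\Sigma$ is the surface measure on $\Sigma$. In $L^pL^q$ the first exponent refers to time. Functions are real
valued.

A \emph{mollifier at frequency $\lambda$} is the convolution with a smooth kernel supported in the unit ball, rescaled to
the ball of radius $1/\lambda$ with its $L^1$ norm preserved. We write $\Pi_\lambda$ for a mollifier in $(t,x)$ and
$S_\lambda$ for a mollifier in $x$. Constants may depend on the kernels.

\subsection{Waves with rough coefficients}
Fix a symmetric matrix $\bar g$ of signature $(-,+,\dots,+)$ with $\bar g^{00}<0$ and $\bar g^{dd}\neq0$. Fix also a small
closed ball of symmetric matrices centered at $\bar g$ on which these properties persist. A metric $g=(g^{\alpha\beta})$
on $\R^{1+d}$ is \emph{admissible} if it is Lipschitz, takes its values in this ball, and satisfies
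$\|\pa g\|_{L^1L^\infty}\leq1$. We put $P_g=\pa_\alpha g^{\alpha\beta}\pa_\beta$. No constant below depends on the Lipschitz
norm of $g$.

Let $g$ be smooth and admissible, and let $E(v,t)=\|v(t)\|_{L^2}+\|\pa v(t)\|_{L^2}$. On bounded time intervals we have the
energy inequality
\begin{equation}\label{energy}
E(v,t)\lesssim E(v,t')+\|P_gv\|_{L^1L^2},
\end{equation}
as well as its usual version for $\pa v$ in truncated cones. Set $\pi_v=g^{0\beta}\pa_\beta v$, so that $E(v,t)$ is
equivalent to the norm of $(v,\pi_v)(t)$ in $H^1\times L^2$. If $P_gz=0$, then
\begin{equation}\label{green}
\frac d{dt}\int(\pi_vz-v\pi_z)\,dx=\int (P_gv)\,z\,dx .
\end{equation}
Hence, by duality with \eqref{energy},
\begin{equation}\label{dualenergy}
\|z(t)\|_{L^2}\lesssim\|(z,\pi_z)(t')\|_{L^2\times H^{-1}} .
\end{equation}
The dispersive input is the following result of Tataru \cite[Theorem 1.1]{Tat3}.

\begin{theo}[\cite{Tat3}]\label{thtataru}
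Let $p>2$ and $q<\infty$ satisfy $\frac2p+\frac{d-1}q\leq\frac{d-1}2$, and let $r=\frac d2-\frac dq-\frac1p$. If $g$ is smooth
and admissible, and $I$ is an interval with $|I|\leq1$ and $|I|\,\|\pa^2g\|_{L^1(I,L^\infty)}\lesssim1$, then
\[
\big\||\nabla|^{-r}\nabla v\big\|_{L^p(I,L^q)}\lesssim\|\pa v\|_{L^\infty(I,L^2)}+\|P_gv\|_{L^1(I,L^2)} .
\]
\end{theo}
For each $p>p_d$ there is such a $q$. Bernstein's inequality then gives, for any $t'\in I$,
\begin{equation}\label{strich}
\|\nabla S_\lambda v\|_{L^p(I,L^\infty)}\lesssim\lambda^{\frac d2-\frac1p}\big(E(v,t')+\|P_gv\|_{L^1(I,L^2)}\big).
\end{equation}

We also need a commutator bound. If $K$ is the kernel of $\Pi_\lambda$, then
\[
[P_g,\Pi_\lambda]u=[g^{\alpha\beta},\pa_\alpha\pa_\beta K*]u+(\pa_\alpha g^{\alpha\beta})\,\pa_\beta K*u
+\pa_\alpha K*\big((\pa_\beta g^{\alpha\beta})u\big).
\]
For every vector $b\in\R^{1+d}$ we have
\begin{equation}\label{transl}
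\|g-g(\cdot-b)\|_{L^1L^\infty}\lesssim|b|\,\|\pa g\|_{L^1L^\infty}.
\end{equation}
Therefore, for admissible $g$,
\begin{equation}\label{commut}
\|[P_g,\Pi_\lambda]u\|_{L^1L^2}\lesssim\lambda\|u\|_{L^\infty L^2}.
\end{equation}

\subsection{Dissipative mixed problems}\label{secmixed}
Consider, for $V=(V_1,\dots,V_N)$ with values in a small ball centered at $0$,
\begin{equation}\label{sys}
A^\alpha(V)\pa_\alpha V=0\ \text{ in }\Omega_T,\qquad V_1=h\ \text{ on }\Sigma_T,\qquad V|_{t=0}=V_{in}.
\end{equation}
We assume that on this ball the $A^\alpha$ are smooth and symmetric, that $A^0>0$, that $A^d$ is invertible with exactly one
positive eigenvalue, and that for some $C>0$
\begin{equation}\label{dissip}
A^d(V)Y\cdot Y\leq -C^{-1}|Y|^2+C|Y_1|^2 .
\end{equation}
A \emph{monomial of weight $j$} is an expression $b(V)\nabla^{j_1}V\cdots\nabla^{j_r}V$ with $b$ smooth, $j_i\geq1$ and
$\sum j_i=j$. By the equation, any derivative of $V$ of order $j\geq1$ in $(t,x)$ is a sum of such monomials. We denote by
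$\mathcal P_j(V)$ the expression obtained in this way for $\pa_t^jV_1$, and $\mathcal P_0(V)=V_1$.

We use the classical existence theorem for this problem (see \cite{RM,Scho,Gues} and \cite[chapter 11]{BS}).
\emph{Let $V_{in}$ and $h$ belong to all Sobolev spaces, with $\|V_{in}\|_{L^\infty}$ small and
$\mathcal P_j(V_{in})|_{y=0}=\pa_t^jh|_{t=0}$ for all $j$. Then \eqref{sys} has a unique local solution belonging to all
Sobolev spaces. It can be continued as long as $V$ stays in a compact part of the ball and $\pa V$ stays bounded.} We call
such solutions smooth.

\begin{lemma}\label{lemenergy}
For every $m\in\N$ there is $\delta_m>0$ with the following property. Let $V,V'$ be smooth solutions on $\Omega_T$, $T\leq1$,
and assume that $\|V\|_{L^\infty}+\|\pa V\|_{L^1L^\infty}\leq\delta_m$, and likewise for $V'$. Then, uniformly in $T$,
\begin{align}
\|V\|_{L^\infty H^m}+\sum_{j\leq m}\|\pa_{t,x'}^jV\|_{L^2(\Sigma_T)}&\lesssim\|V_{in}\|_{H^m}+\|h\|_{H^m(\Sigma)},\label{high}\\
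\|V-V'\|_{L^\infty L^2}+\|V-V'\|_{L^2(\Sigma_T)}&\lesssim\|V_{in}-V'_{in}\|_{L^2}+\|h-h'\|_{L^2(\Sigma)}.\label{diff}
\end{align}
\end{lemma}
\begin{proof}
An integration by parts and \eqref{dissip} give
\begin{equation}\label{basic}
\|Y\|_{L^\infty L^2}+\|Y\|_{L^2(\Sigma_T)}\lesssim\|Y(0)\|_{L^2}+\|Y_1\|_{L^2(\Sigma_T)}+\|A^\alpha(V)\pa_\alpha Y\|_{L^1L^2}.
\end{equation}
For $Y=V-V'$ the last integrand is $O(|Y||\pa V'|)$ and can be absorbed. This proves \eqref{diff}.

By the Gagliardo--Nirenberg inequalities, a monomial with at least two differentiated factors has $L^2$ norm
$O(\|V\|_{L^\infty}\|\nabla^jV\|_{L^2})$ if its weight is $j$, and $O(\|\nabla V\|_{L^\infty}\|\nabla^jV\|_{L^2})$ if its weight
is $j+1$. Apply \eqref{basic} to $Y=\pa^j_{t,x'}V$, $1\leq j\leq m$. The source is a sum of monomials of the second kind. Since
$A^d$ is invertible, $\nabla^jV$ is a combination of the derivatives $\pa^j_{t,x'}V$ and of monomials of the first kind. Both
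errors are $O(\delta_m\|\nabla^jV\|_{L^\infty L^2})$ and can be absorbed. This proves \eqref{high}.
\end{proof}

The computation leading to \eqref{diff} only requires $V,V'$ to be continuous, with derivatives locally in $L^1L^\infty$. It can
be carried out in truncated cones, with Gronwall's lemma in place of the smallness of $\pa V$ and $\pa V'$. It gives local
uniqueness for \eqref{sys} in this class.

Finally, we recall a consequence of real interpolation. For $0<s<m$, on $\R^d_+$ or on $\Sigma_T$,
\begin{equation}\label{sum}
\Big\|\sum_kY^k\Big\|_{H^s}^2\lesssim\sum_k\big(2^{sk}\|Y^k\|_{L^2}+2^{(s-m)k}\|Y^k\|_{H^m}\big)^2 .
\end{equation}

\section{Linear estimates}\label{seclin}
In this section $\lambda\geq2$, $p_d<p<\infty$, and
\[
\theta=\lambda^{-1/3},\qquad s(p)=\frac d2+1-\frac2{3p}.
\]
Note that $s(p_d)=s_d$. Our goal is the following estimate.

\begin{theo}\label{thlin}
Let $g$ be admissible. Let $u$, $f^\alpha$, $h^\alpha$ be supported in $0\leq t\leq1$ and satisfy
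\[
P_gu=\pa_\alpha\big(f^\alpha+h^\alpha\delta_\Sigma\big)\quad\text{in }\R^{1+d}.
\]
Then
\[
\|\nabla S_\lambda\Pi_\lambda u\|_{L^pL^\infty}\lesssim\lambda^{s(p)}\log\lambda\,
\big(\|u\|_{L^\infty L^2}+\|f\|_{L^1L^2}+\|h\|_{L^2(\Sigma)}\big).
\]
\end{theo}

The regularization of the metric and the subdivision of time are those of Tataru \cite{Tat3}. The source on $\Sigma$ is
estimated by duality with the traces of free waves. Audiard \cite{Aud} used such a duality, for the Schr\"odinger equation with
constant coefficients, to prove Strichartz estimates under a Kreiss--Lopatinskii condition. For smooth metrics and curved
boundaries, the loss of $1/6$ derivative in traces appears in \cite{Tat1}.

\subsection{Traces on short time intervals}
\begin{lemma}\label{lemtrace}
Let $g_0$ be a constant admissible metric, and let $g$ be a smooth symmetric matrix with
$\|g-g_0\|_{L^\infty}+\|\pa g\|_{L^1L^\infty}\lesssim\theta$. Let $w\in C_c^\infty(\R^{1+d})$ be supported in a time interval of
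length $O(\theta)$. Then
\[
\|w\|_{L^2(\Sigma)}\lesssim\theta^{-1/2}\Big(\sum_{j\leq2}\lambda^{-j}\|\pa^jw\|_{L^\infty L^2}
+\lambda^{-1}\|g^{\alpha\beta}\pa_\alpha\pa_\beta w\|_{L^1L^2}\Big).
\]
\end{lemma}
\begin{proof}
Normalize the parenthesis to $1$. In particular
\begin{equation}\label{L2tx}
\|w\|^2_{L^2(\R^{1+d})}\lesssim\theta,\qquad\|\pa w\|^2_{L^2(\R^{1+d})}\lesssim\theta\lambda^2 .
\end{equation}
Consider the constant vector field $N=(g_0^{dd})^{-1}g_0^{d\alpha}\pa_\alpha$, which satisfies $Ny=1$. We make a
Littlewood--Paley decomposition with respect to the symbol of $N$:
\[
w=w_{low}+\sum_{\eta\in\theta^{-2}2^{\N}}w_\eta .
\]
The modulus of this symbol is $O(\theta^{-2})$ on the spectrum of $w_{low}$, and comparable to $\eta$ on the spectrum of
$w_\eta$. Each piece is a convolution of $w$ along $N$ with a rescaled Schwartz function. Integrating along $N$,
\[
\|w_{low}\|_{L^2(\Sigma)}^2\leq2\|w_{low}\|_{L^2}\|Nw_{low}\|_{L^2}\lesssim\theta^{-1}.
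\]
We shall prove that
\begin{equation}\label{dyadic}
\|w_\eta\|^2_{L^2(\Sigma)}\lesssim\lambda/\eta .
\end{equation}
As $\lambda\theta^2=\theta^{-1}$, the lemma follows by summation.

Fix $\eta$ and write $v=w_\eta$. It satisfies \eqref{L2tx}, and its norms in $L^\infty L^2$ obey $\|v\|\lesssim1$,
$\|\pa v\|\lesssim\lambda$, $\|Nv\|\lesssim\eta$. We commute $g$ with the convolution by means of \eqref{transl}. Since
$\theta\lambda=\theta^{-2}\leq\eta$,
\[
\|g^{\alpha\beta}\pa_\alpha\pa_\beta v\|_{L^1L^2}\lesssim\lambda+\eta^{-1}\theta\lambda^2\lesssim\lambda,
\qquad\text{hence}\qquad\|P_gv\|_{L^1L^2}\lesssim\lambda .
\]
Let $\varphi(y)=\arctan(\eta y/R)$, where $R\geq1$ will be fixed below. Then $0<\varphi'\leq\eta$ and
$|\varphi''|\leq\eta\varphi'/R$. Multiply $P_gv$ by $\varphi Nv+\frac12\varphi'v$ and integrate over $\R^{1+d}$. We obtain
\[
\int g^{d\alpha}\pa_\alpha v\,\Big(\varphi'Nv+\frac12\varphi''v\Big)
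=\frac12\int\varphi\,(Ng^{\alpha\beta})\pa_\alpha v\,\pa_\beta v-\int P_gv\,\Big(\varphi Nv+\frac12\varphi'v\Big).
\]
The right hand side is $O(\theta\lambda^2+\lambda\eta)=O(\lambda\eta)$. On the left,
$g^{d\alpha}\pa_\alpha v=g_0^{dd}Nv+e$ with $|e|\lesssim\theta|\pa v|$, and by \eqref{L2tx}
\[
\int\varphi'e^2\lesssim\eta\,\theta^3\lambda^2=\lambda\eta .
\]
The Cauchy--Schwarz inequality now yields, uniformly in $R$,
\begin{equation}\label{moraw}
\int\varphi'|Nv|^2\lesssim\lambda\eta+\frac{\eta^2}{R^2}\int\varphi'v^2 .
\end{equation}
By the spectral localization, $\eta v=\int\eta K(\eta b)\,(Nv)(\cdot-bN)\,db$ for a fixed Schwartz function $K$. Moreover
$\varphi'(y+b)\leq2(1+\eta^2b^2)\varphi'(y)$. Minkowski's inequality therefore gives, again uniformly in $R$,
\[
\eta^2\int\varphi'v^2\lesssim\int\varphi'|Nv|^2 .
\]
We fix $R$ large enough to absorb the last term of \eqref{moraw}. Since $\varphi'\gtrsim\eta$ for $|y|\leq1/\eta$, we get
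\[
\int_{|y|\leq1/\eta}\big(|Nv|^2+\eta^2v^2\big)\lesssim\lambda .
\]
The one dimensional trace inequality along $N$ gives \eqref{dyadic}.
\end{proof}

Now let $g$ be admissible. Let $g_*$ be its regularization in $(t,x)$ at frequency $\theta^{-2}$, with a nonnegative kernel of
integral $1$. It is admissible, and we write $P_*=P_{g_*}$. Set
\[
\ell(t)=\theta^{-2}\int_{|t'-t|\leq10\theta^2}\|\pa g(t')\|_{L^\infty}\,dt' .
\]
Then
\begin{equation}\label{gstar}
\int\ell\,dt\leq20,\qquad\|g-g_*\|_{L^1L^\infty}\lesssim\theta^2,\qquad\|\pa^2g_*(t)\|_{L^\infty}\lesssim\theta^{-2}\ell(t).
\end{equation}

\begin{prop}\label{proptrace}
Let $I\subset[-2,3]$ be an interval with $\int_I(1+\ell)\,dt\leq\theta$. Let $z$ be a smooth solution of $P_*z=0$ with
$\|z(t)\|_{L^2}\leq1$ for $|t|\leq20$. Then
\[
\|\pa\Pi_\lambda z\|_{L^2(\Sigma\cap\{t\in I\})}\lesssim\lambda\theta^{-1/2}.
\]
\end{prop}
\begin{proof}
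At each time the trace has norm $O(\lambda^{3/2})$ in $L^2(\R^{d-1})$. This suffices if $|I|\leq\theta^2$. We therefore assume
that $r=|I|\in[\theta^2,\theta]$. Let $I_n$ be the $n\theta^2$-neighbourhood of $I$. By the definition of $\ell$,
$\|\pa g\|_{L^1(I_9,L^\infty)}\leq\int_I\ell\,dt$, and thus
\begin{equation}\label{smallg}
\|\pa g_*\|_{L^1(I_8,L^\infty)}\leq\theta .
\end{equation}
For a multi-index $\nu$, let $z_\nu=\lambda^{-|\nu|}\pa^\nu\Pi_\lambda z$. This is a mollification of $z$, with another kernel.
Hence $\|z_\nu\|_{L^\infty(I_1,L^2)}\lesssim1$, and by \eqref{commut}
\[
\|g_*^{\alpha\beta}\pa_\alpha\pa_\beta z_\nu\|_{L^1(I_1,L^2)}\lesssim\lambda .
\]
Tile $\R^d$ by cubes $Q$ of side $r$, and put
\[
e_Q=\sum_{1\leq|\nu|\leq3}\|z_\nu\|_{L^\infty(I_1,L^2(2Q))}
+\lambda^{-1}\sum_{|\nu|=1}\|g_*^{\alpha\beta}\pa_\alpha\pa_\beta z_\nu\|_{L^1(I_1,L^2(2Q))}.
\]
Apply the energy inequality in truncated cones to the $z_\nu$ with $|\nu|\leq2$. As $|I_1|\leq3r$, it bounds the first sum by the
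initial energies and the sources on a fixed dilate of $Q$. These dilates have bounded overlap, so Minkowski's inequality gives
$\sum_Qe_Q^2\lesssim1$.

By \eqref{smallg} there is $t_*\in I$ with $\|\pa g_*(t_*)\|_{L^\infty}\leq\theta/r$. Let $g_0$ be the value of $g_*$ at time $t_*$
at the center of $Q$. Moving first in space at time $t_*$, and then in time, we see that $|g_*-g_0|\lesssim\theta$ on
$I_2\times3Q$.

Choose a cutoff $\chi$ equal to $1$ on $I\times Q$ and supported in $I_1\times2Q$, and a cutoff $\tilde\chi$ equal to $1$ on
$I_1\times2Q$ and supported in $I_2\times3Q$. We take products of cutoffs at scale $\theta^2$ in time and $r$ in space. In
$L^1L^\infty$, their first derivatives are then $O(1)$ and their second derivatives are $O(\lambda)$. Lemma \ref{lemtrace} applies to
the matrix $g_0+\tilde\chi(g_*-g_0)$ and to $w=\chi z_\nu$, $|\nu|=1$. It gives
\[
\|z_\nu\|_{L^2(\Sigma\cap(I\times Q))}\lesssim\theta^{-1/2}e_Q .
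\]
It remains to square and to sum over $Q$.
\end{proof}

\subsection{Proof of theorem \ref{thlin}}
Normalize the parenthesis in the statement to $1$, and let $v=\Pi_\lambda u$. Then $E(v,t)\lesssim\lambda$ for all $t$, and
\[
P_*v=\mathcal F+\Pi_\lambda\pa_\alpha(h^\alpha\delta_\Sigma),\qquad
\mathcal F=\Pi_\lambda\pa_\alpha f^\alpha+[P_g,\Pi_\lambda]u+(P_*-P_g)v .
\]
By \eqref{commut} and \eqref{gstar}, $\|\mathcal F\|_{L^1L^2}\lesssim\lambda+\theta^2\lambda^2\lesssim\lambda/\theta$.

\paragraph{Subdivision of time}
The intervals $J_j=[j/\lambda,(j+1)/\lambda]$ which meet $[-1,2]$ will be called cells. On their union, the function
\[
\varpi(t)=1+\ell(t)+\theta\lambda^{-1}\|\mathcal F(t)\|_{L^2}+\|h(t)\|_{L^2}^2
\]
has integral $O(1)$. Group consecutive cells greedily into intervals $I$, each of which is either a single cell or satisfies
$\int_I\varpi\leq\theta$. Any two consecutive groups carry a mass larger than $\theta$, so there are $O(1/\theta)$ groups. It is
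enough to prove, for each of them, that
\begin{equation}\label{goal}
\|\nabla S_\lambda v\|_{L^p(I,L^\infty)}\lesssim\lambda^{1+\frac d2-\frac1p}\log\lambda .
\end{equation}
Indeed, the summation over $I$ costs a factor $\theta^{-1/p}=\lambda^{1/(3p)}$.

On a single cell, \eqref{goal} is Bernstein's inequality. Assume now that $\int_I\varpi\leq\theta$. Then proposition \ref{proptrace}
applies on $I$. So does \eqref{strich} for the metric $g_*$, because $|I|\,\|\pa^2g_*\|_{L^1(I,L^\infty)}\lesssim1$ by \eqref{gstar}.

\paragraph{Splitting of the source}
Put
\[
H_j=\Pi_\lambda\pa_\alpha(1_{J_j}h^\alpha\delta_\Sigma),\qquad \beta_j=\|1_{J_j}h\|_{L^2(\Sigma)}.
\]
The function $H_j$ is supported in time in $J_{j-1}\cup J_j\cup J_{j+1}$, and $\|H_j\|_{L^2(\R^{1+d})}\lesssim\lambda^{3/2}\beta_j$. Thus
\begin{equation}\label{Hj}
\|H_j\|_{L^1L^2}\lesssim\lambda\beta_j .
\end{equation}
Let $\mathcal J$ be the set of $j$ for which these three cells lie in $I$. Then $\sum_{\mathcal J}\beta_j^2\leq\theta$. For
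$j\in\mathcal J$, let $v_j$ be the solution of $P_*v_j=H_j$ which vanishes in the past.

On $I$, the difference $v-\sum_{\mathcal J}v_j$ has initial energy $O(\lambda)$. Its source consists of $\mathcal F$ and of at most four
of the $H_j$, so it is $O(\lambda)$ in $L^1(I,L^2)$. By \eqref{strich}, this difference satisfies \eqref{goal}.

Let $\tilde v_j$ be the solution of $P_*\tilde v_j=0$ which coincides with $v_j$ after $J_{j+1}$. For $t\in J_i$,
\begin{equation}\label{split}
\sum_{j\in\mathcal J}v_j=\sum_{j\in\mathcal J,\ |j-i|\leq1}v_j+\sum_{j\in\mathcal J,\ j\leq i-2}\tilde v_j .
\end{equation}
By \eqref{energy}, \eqref{Hj} and Bernstein's inequality,
\[
\|\nabla S_\lambda v_j\|_{L^p(J_i,L^\infty)}\lesssim\lambda^{1+\frac d2-\frac1p}\beta_j .
\]
Since $p\geq2$, the first sum in \eqref{split} satisfies \eqref{goal}.

\paragraph{The emitted waves}
We claim that for every $\mathcal K\subset\mathcal J$, the function $\tilde v_{\mathcal K}=\sum_{\mathcal K}\tilde v_j$ satisfies, at
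$t_1=\sup I$,
\begin{equation}\label{emit}
E(\tilde v_{\mathcal K},t_1)\lesssim\lambda\theta^{-1/2}\Big(\sum_{j\in\mathcal K}\beta_j^2\Big)^{1/2}.
\end{equation}
Let $z$ solve $P_*z=0$, with $(z,\pi_z)(t_1)$ smooth, compactly supported and of norm $1$ in $L^2\times H^{-1}$. By \eqref{green},
\[
\int\big(\pi_{\tilde v_{\mathcal K}}z-\tilde v_{\mathcal K}\pi_z\big)(t_1)\,dx=\sum_{j\in\mathcal K}\iint H_j\,z\,dx\,dt
=-\sum_{j\in\mathcal K}\int_\Sigma1_{J_j}h^\alpha\,\pa_\alpha\Pi_\lambda^*z .
\]
The adjoint $\Pi_\lambda^*$ is also a mollifier. Hence \eqref{dualenergy} and proposition \ref{proptrace} bound the last expression by
the right hand side of \eqref{emit}. Taking the supremum over $z$ proves the claim.

We conclude with the dyadic argument of Rademacher and Menshov (compare \cite{CK}). The set $\mathcal J$ is an interval of $O(\lambda)$
integers. Each of its initial segments is a disjoint union of dyadic blocks $\mathcal K\subset\mathcal J$, with at most one block of each
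of the $O(\log\lambda)$ possible sizes $2^n$. The contribution of the second sum in \eqref{split} to \eqref{goal} is therefore at most
\[
\sum_n\Big\|\Big(\sum_{|\mathcal K|=2^n}\|\nabla S_\lambda\tilde v_{\mathcal K}(t)\|^2_{L^\infty}\Big)^{1/2}\Big\|_{L^p(I)}
\leq\sum_n\Big(\sum_{|\mathcal K|=2^n}\|\nabla S_\lambda\tilde v_{\mathcal K}\|^2_{L^p(I,L^\infty)}\Big)^{1/2}.
\]
By \eqref{strich} and \eqref{emit}, each term of the sum over $n$ is bounded by a constant times
\[
\lambda^{1+\frac d2-\frac1p}\,\theta^{-1/2}\Big(\sum_{j\in\mathcal J}\beta_j^2\Big)^{1/2}\leq\lambda^{1+\frac d2-\frac1p}.
\]
This proves \eqref{goal} and the theorem.\qed

\subsection{An estimate on the half space}
\begin{coro}\label{corohalf}
Let $T\leq1$ and $n\geq1$. Let $g$ be a Lipschitz symmetric matrix on $\Omega_T$, with
$\|g-\bar g\|_{L^\infty}+\|\pa g\|_{L^1L^\infty}$ small enough. For a smooth one-form $Z=Z_\mu dx^\mu$ on $\Omega_T$, put
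\[
\mathcal N(Z)=\|Z\|_{L^\infty L^2}+\|Z\|_{L^2(\Sigma_T)}+\|dZ\|_{L^1L^2}+\|g^{\mu\nu}\pa_\mu Z_\nu\|_{L^1L^2},
\]
where the norms of $Z$ include all its components. Then, for $\Lambda\geq2$ and uniformly in $T$,
\[
\|\nabla Z\|_{L^pL^\infty}\lesssim\Lambda^{s(p)}\log\Lambda\ \mathcal N(Z)+\Lambda^{-1/p}\|\nabla Z\|_{L^\infty(\Omega_T)}
+\Lambda^{-n}\|\pa^{n+1}Z\|_{L^\infty(\Omega_T)} .
\]
\end{coro}
\begin{proof}
The second term controls the times at distance less than $2/\Lambda$ from $0$ or $T$. In particular we may assume $T>4/\Lambda$.

Extend $g$ by even reflection across $y=0$, $t=0$ and $t=T$. Then multiply $g-\bar g$ by a time cutoff equal to $1$ on $[0,T]$ and
supported in $[-T,2T]$. The resulting metric is admissible.

Let $\chi\in C_c^\infty(0,T)$ be equal to $1$ on $[1/\Lambda,T-1/\Lambda]$, with $\|\chi'\|_{L^1}=2$. Set $u_\mu=\chi1_{y>0}Z_\mu$. The
distributions
\[
\pa_\nu u_\gamma-\pa_\gamma u_\nu,\qquad \pa_\mu(g^{\mu\nu}u_\nu),\qquad (\pa_\gamma g^{\mu\nu})u_\nu
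\]
all have the form $f+h\delta_\Sigma$, with $\|f\|_{L^1L^2}+\|h\|_{L^2}\lesssim\mathcal N(Z)$. Moreover
\[
P_gu_\gamma=\pa_\mu\big(g^{\mu\nu}(\pa_\nu u_\gamma-\pa_\gamma u_\nu)\big)+\pa_\gamma\pa_\mu(g^{\mu\nu}u_\nu)
-\pa_\mu\big((\pa_\gamma g^{\mu\nu})u_\nu\big).
\]
So theorem \ref{thlin} applies to each $u_\gamma$.

Choose the kernels of $S_\Lambda$ and $\Pi_\Lambda$ supported in $\{y<0\}$, with integral $1$ and vanishing moments of orders
$1,\dots,n-1$. For $y\geq0$ and $2/\Lambda\leq t\leq T-2/\Lambda$, the convolution $S_\Lambda\Pi_\Lambda u$ only involves points where
$u=Z$. There, Taylor's formula gives $|\nabla Z-\nabla S_\Lambda\Pi_\Lambda u|\lesssim\Lambda^{-n}\|\pa^{n+1}Z\|_{L^\infty}$.
\end{proof}

\section{Local existence near a planar shock}\label{secloc}
\subsection{Straightening the front}
One computes $\pa F^\alpha/\pa U_\beta=\rho\,a^{\alpha\beta}(U)$, where
\[
a(\xi,\xi)=\sum_{j=1}^d\xi_j^2-c^{-2}\Big(\xi_0+\sum_{j=1}^dU_j\xi_j\Big)^2 .
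\]
Away from the front, the equation is thus $a^{\alpha\beta}(\pa\Phi)\pa_\alpha\pa_\beta\Phi=0$.

We use a two-sided variant of the partial hodograph transform of \cite{MT}. Consider a shock solution whose front is a graph
$x_d=\gamma(t,x')$ and whose states are close to $\bar U^\pm$. For $y>0$, define $\psi(t,x',y)\in(\gamma-y,\gamma+y)$ and the maps
$\kappa^\pm$ by
\begin{equation}\label{hodo}
\kappa^\pm(t,x',y)=(t,x',\psi\pm y),\qquad \Phi^+\circ\kappa^+-\Phi^-\circ\kappa^-=(\bar v^++\bar v^-)\,y .
\end{equation}
As $\psi$ runs through $[\gamma-y,\gamma+y]$, the left hand side decreases strictly from about $2\bar v^-y$ to about $2\bar v^+y$. So
$\psi$ is well defined and of class $C^1$, and it extends by $\gamma$ on $y=0$.

From now on $U^\pm=(\pa\Phi^\pm)\circ\kappa^\pm$ and $U=(U^+,U^-)$. Differentiating \eqref{hodo}, we find $d\psi=\sigma(U)$, where
\begin{equation}\label{sigma}
\sigma(U)=\frac1{[U_d]}\Big((\bar v^++\bar v^--U_d^+-U_d^-)\,dy-\sum_{\alpha<d}[U_\alpha]\,dx^\alpha\Big),\qquad\sigma(\bar U)=0 .
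\end{equation}
In particular, the maps $\kappa^\pm$ are bi-Lipschitz $C^1$ diffeomorphisms onto the two sides of the front.

For \emph{any} function $U$ close to $\bar U$, define two coframes by
\[
e_\pm^\alpha=dx^\alpha\quad(\alpha<d),\qquad e_\pm^d=\sigma(U)\pm dy,
\]
and let $(D^\pm_\alpha)$ be the dual frames. Their coefficients are smooth functions of $U$. A shock solution satisfies
\begin{equation}\label{divcurl}
D^\pm_\alpha U^\pm_\beta=D^\pm_\beta U^\pm_\alpha,\qquad a^{\alpha\beta}(U^\pm)D^\pm_\alpha U^\pm_\beta=0,
\end{equation}
together with $G(U)=0$ on $y=0$. The front no longer appears as an unknown.

\subsection{Symmetrization}\label{secsym}
We use the energy current associated with a timelike vector. For a constant vector $X$, let $B^\alpha$ be the symmetric matrix of the
quadratic form
\[
\xi\mapsto X^\alpha a(\xi,\xi)-2(X\cdot\xi)\,a^{\alpha\beta}\xi_\beta .
\]
If $X$ and a covector $\zeta$ are both timelike and $X\cdot\zeta>0$, then $B^\alpha\zeta_\alpha$ is positive definite. On either side,
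\begin{equation}\label{Bsys}
(B^\alpha D_\alpha U)^\beta=a^{\beta\gamma}X^\alpha(D_\alpha U_\gamma-D_\gamma U_\alpha)-X^\beta a^{\alpha\gamma}D_\alpha U_\gamma .
\end{equation}
Hence \eqref{divcurl} implies
\begin{equation}\label{sym}
B_\pm^\alpha D^\pm_\alpha U^\pm=0 .
\end{equation}
We now choose $X^\pm$. The computations are made at $U=\bar U$, where $D_\alpha^\pm=\pa_\alpha$ for $\alpha<d$ and $D_d^\pm=\pm\pa_y$.

\paragraph{The supersonic side}
Take $X^-=(1,0,\dots,0,\bar v^-)$, which is timelike. The covectors $dt$ and $dx_d$ are timelike, the latter because
$\bar v^->\bar c^-$. So $B_-^0>0$, and the coefficient $-B_-^d$ of $\pa_y$ is negative definite.

\paragraph{The subsonic side}
Write $c=\bar c^+$, $\mu=1-(\bar v^+/c)^2>0$, $\xi'=(\xi_1,\dots,\xi_{d-1})$ and $\xi_*=a^{d\beta}\xi_\beta$. Then
$(\xi_0,\xi',\xi_*)$ are linear coordinates, and
\[
\mu\,a(\xi,\xi)=\xi_*^2-c^{-2}\xi_0^2+\mu|\xi'|^2 .
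\]
Define $X^+$ by $X^+\cdot\xi=\xi_0-\epsilon_0\xi_*$. For small $\epsilon_0>0$ it is timelike and $B^0_+>0$. Its last component is
$-\epsilon_0\mu$, and
\[
B^d_+\xi\cdot\xi=-2\xi_0\xi_*+\epsilon_0(\xi_*^2+c^{-2}\xi_0^2)-\epsilon_0\mu|\xi'|^2 .
\]
For small $\epsilon_0$ this form is nondegenerate and has exactly one positive eigenvalue. By \eqref{planar}, the differential of $G$ with
respect to $U^+$ is
\[
\xi\mapsto\bar\rho^+[\bar v]\,\xi_*+[\bar\rho]\,\xi_0=\bar\rho^+[\bar v]\,(\xi_*-\xi_0/\bar v^-).
\]
On its kernel $\xi_0\xi_*=\xi_0^2/\bar v^-$. Thus $B_+^d$ is negative definite on this kernel if $\epsilon_0$ is small enough. We fix such an
$\epsilon_0$.

\paragraph{The coupled system}
Multiply the $-$ equation in \eqref{sym} by a large constant. The coefficient of $\pa_y$ in the coupled system is then negative definite on
the kernel of the full differential of $G$.

Choose a local diffeomorphism $V=\Theta(U)$ with $\Theta(\bar U)=0$ and $V_1=G(U)$, and multiply the system on the left by the transpose of
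$\pa U/\pa V$. It takes the form \eqref{sys}, and all the assumptions of section \ref{secmixed} hold near $V=0$. The condition \eqref{RH}
corresponds to $h=0$. It will be useful to allow any $h\in H^s(\Sigma)$. The \emph{compatibility conditions} are
\begin{equation}\label{compa}
\mathcal P_j(V_{in})|_{y=0}=\pa_t^jh|_{t=0},\qquad0\leq j<s-1/2 .
\end{equation}
They make sense for $V_{in}\in H^s$: since $s>d/2$, the map $\mathcal P_j$ is continuous from $H^s$ to $H^{s-j}$.

Given data \eqref{data} satisfying \eqref{size}, the relation \eqref{hodo} at $t=0$ reads
\begin{equation}\label{psi0}
[\bar v]\,\psi_0+\phi_0^+(x',\psi_0+y)-\phi_0^-(x',\psi_0-y)=0 .
\end{equation}
It has a unique solution $\psi_0$. We set $U_{in}^\pm=(\Phi_1^\pm,\nabla\Phi_0^\pm)(x',\psi_0\pm y)$, and say that
$V_{in}=\Theta(U_{in})$ \emph{derives from} $(\phi_0^\pm,\phi_1^\pm)$.

\begin{lemma}\label{lemconstraint}
Let $V=\Theta(U)$ be a smooth solution of \eqref{sys}, with any $h$, and assume that $V_{in}$ derives from smooth potentials. Then
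\eqref{divcurl} holds, and the forms $\sigma(U)$ and $\omega^\pm=U^\pm_\alpha e_\pm^\alpha$ are closed.
\end{lemma}
\begin{proof}
Let $R^\pm=dU^\pm_\alpha\wedge e_\pm^\alpha$ and $\mathcal X^\pm=(X^\pm)^\alpha D^\pm_\alpha$. Contract \eqref{Bsys} with $a^{-1}X$. The first
term disappears by antisymmetry, and $X$ is not null. So \eqref{sym} gives the second equation of \eqref{divcurl}, and then
$\iota_{\mathcal X^\pm}R^\pm=0$.

By \eqref{sigma}, $\omega^+-\omega^-=(\bar v^++\bar v^-)dy$. Also $d\omega^\pm=R^\pm+U_d^\pm d\sigma$. Therefore
\[
[U_d]\,d\sigma=R^--R^+,\qquad dR^\pm=-dU_d^\pm\wedge d\sigma .
\]
By Cartan's formula, the Lie derivative of $R^\pm$ along $\mathcal X^\pm$ is $O(|R^+|+|R^-|)$.

The pullbacks of $\sigma$ and $\omega^\pm$ to $t=0$ are exact, so the pullback of $R^\pm$ vanishes. Since $\mathcal X^\pm$ is transverse to
$t=0$ and $\iota_{\mathcal X^\pm}R^\pm=0$, we have $R^\pm=0$ at $t=0$. Both fields $\mathcal X^\pm$ have a positive $t$ component and a negative
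$y$ component, so their backward trajectories stay in $y\geq0$. Gronwall's lemma gives $R^\pm=0$, and the lemma follows.
\end{proof}

The core of the nonlinear argument is the next statement.

\begin{prop}\label{propmain}
There are $\delta>0$ and $p>p_d$, and for each $M\geq1$ there is $T>0$, with the following property. Let $V_{in}$ derive from data satisfying
\eqref{size}, let $\|h\|_{H^s(\Sigma)}\leq M$, and assume \eqref{compa}. Then \eqref{sys} has a solution with
\[
V\in C([0,T],H^s),\qquad V|_{y=0}\in H^s(\Sigma_T),\qquad\pa V\in L^pL^\infty,\qquad \|V\|_{L^\infty}\lesssim\delta .
\]
It satisfies \eqref{divcurl}, and the forms $\sigma(U)$ and $\omega^\pm$ are closed.
\end{prop}

We follow the regularization scheme of Bona and Smith \cite{BoS}, in its formulation with frequency envelopes \cite{IT}. The Strichartz
estimate will be applied to the difference of two consecutive approximations.

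\subsection{Regularization of the data}
Fix $p>p_d$, $\epsilon>0$ and integers $n,m$ such that
\begin{equation}\label{param}
(1+\epsilon)s(p)<s,\qquad n\epsilon\geq2,\qquad m>\max(n+1+d/2,\ s+1).
\end{equation}
Let $\mathcal T_k$, $k\geq0$, be smooth Fourier truncations at frequency $2^k$, and let $\mathcal T_{-1}=0$. Let $\tilde c_k$ be the norm of
$(\mathcal T_k-\mathcal T_{k-1})(\phi_0^\pm,\phi_1^\pm,h)$ in $H^{s+1}\times H^s\times H^s$. Choose $0<\tau<\operatorname{dist}(s,\N+1/2)$, and put
\[
c_k=\sum_j2^{-\tau|j-k|}\tilde c_j .
\]
Then $\|(c_k)\|_{\ell^2}\lesssim M$ and $c_j\leq2^{\tau|j-k|}c_k$.

Let $V_{in}^k$ derive from $\mathcal T_k(\phi_0^\pm,\phi_1^\pm)$. In particular $V_{in}^{-1}=0$. These data are not compatible in general. We
restore compatibility by changing the boundary datum.

\begin{lemma}\label{lemdata}
Let $k\geq0$ and $\lambda=2^k$. Then $\|V^k_{in}\|_{L^\infty}\lesssim\delta$, and for every $j\in\N$
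\begin{equation}\label{indiff}
\|V_{in}^k-V_{in}^{k-1}\|_{H^j}\lesssim\lambda^{j-s}c_k .
\end{equation}
In particular $V_{in}^k\to V_{in}$ in $H^s$. If \eqref{compa} holds, there is $h^k$, belonging to all Sobolev spaces and compatible with
$V_{in}^k$ at all orders, such that
\begin{equation}\label{hk}
\|h^k-\mathcal T_kh\|_{H^j(\Sigma)}\lesssim\lambda^{j-s}c_k,\qquad0\leq j\leq m .
\end{equation}
\end{lemma}
\begin{proof}
Let $w_k^\pm=\mathcal T_k(\phi_1^\pm,\nabla\phi_0^\pm)$, and let $\psi_0^k$, $\kappa_k^\pm$ be the corresponding functions and maps at $t=0$. The
bound in $L^\infty$ is clear.

By \eqref{sigma}, the Jacobian matrices of $\kappa_k^\pm$ are smooth functions of $V_{in}^k$. So, for $j\geq1$, $\nabla^jV_{in}^k$ is a sum of
products of terms $(\nabla^{j_i}w^\pm_k)\circ\kappa_k^\pm$ with $\sum j_i=j$, and with bounded coefficients. The maps $\kappa_k^\pm$ are uniformly
bi-Lipschitz. The inequalities of Bernstein, H\"older and Gagliardo--Nirenberg give
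\begin{equation}\label{inhigh}
\|\nabla^jV_{in}^k\|_{L^\infty}\lesssim\lambda^j\quad(j\geq0),\qquad\|V_{in}^k\|_{H^j}\lesssim\lambda^{j-s}c_k\quad(j\geq s+1).
\end{equation}
Subtracting the equations \eqref{psi0} for $k$ and $k-1$, we find $\|\psi_0^k-\psi_0^{k-1}\|_{L^2}\lesssim\lambda^{-s-1}c_k$. Since
$\|\nabla w_{k-1}^\pm\|_{L^\infty}\lesssim\lambda$, this yields \eqref{indiff} for $j=0$. The other values of $j$ follow from \eqref{inhigh} by
interpolation. The sequence $V^k_{in}$ converges uniformly to $V_{in}$, and in $H^s$ by \eqref{sum}.

Consider the defects of compatibility
\[
b_j^k=\mathcal P_j(V_{in}^k)|_{y=0}-\pa_t^j\mathcal T_kh|_{t=0},\qquad b_j^{-1}=0 .
\]
By \eqref{indiff} and the first bound of \eqref{inhigh}, for all $i,j$,
\[
\|\mathcal P_j(V^k_{in})-\mathcal P_j(V^{k-1}_{in})\|_{H^i}\lesssim\lambda^{i+j-s}c_k .
\]
The function $\pa_t^j(\mathcal T_k-\mathcal T_{k-1})h$ satisfies the same bound. The trace inequality
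$\|f|_{y=0}\|^2_{L^2}\leq2\|f\|_{L^2}\|\pa_yf\|_{L^2}$, and its analogue in $t$, give
\[
\|b_j^k-b_j^{k-1}\|_{H^i}\lesssim\lambda^{i+j+\frac12-s}c_k .
\]
If $i+j+1/2>s$, we sum these bounds over the indices from $0$ to $k$. If $i+j+1/2<s$, then $b^k_j\to0$ as $k\to\infty$ by \eqref{compa}, and we sum
over the indices larger than $k$. In both cases the choice of $\tau$ gives
\[
\|b_j^k\|_{H^i}\lesssim\lambda^{i+j+\frac12-s}c_k .
\]
Let $\chi\in C_c^\infty(\R)$ be equal to $1$ near $0$, and set
\[
h^k=\mathcal T_kh+\sum_{j\geq0}\chi(\mu_jt)\frac{t^j}{j!}\,b_j^k,\qquad \mu_j=\lambda\ \text{ for }j\leq m .
\]
The terms with $j\leq m$ satisfy \eqref{hk}. For $j>m$ we choose $\mu_j$, as in Borel's lemma, so large that the series converges in all Sobolev
spaces and that these terms have total norm at most $\lambda^{-s}c_k$ in $H^m$.
\end{proof}

\subsection{Proof of proposition \ref{propmain}}
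Let $V^k=\Theta(U^k)$ be the maximal smooth solution with data $(V_{in}^k,h^k)$. Put $V^{-1}=0$, $h^{-1}=0$ and $Y^k=V^k-V^{k-1}$. By lemma
\ref{lemconstraint}, each $U^k$ satisfies \eqref{divcurl}. Below, $\delta$ is small independently of $M$ and $k$, and $C_M$ denotes constants which
depend on $M$ but not on $k$ or on the time interval.

\paragraph{One step}
Let $\lambda=2^k$ and $T'\leq1$. Assume that $V^{k-1}$ and $V^k$ exist on $[0,T']$, and that on this interval
\begin{equation}\label{boot}
\|\pa V^{k-1}\|_{L^1L^\infty}\leq\delta,\qquad\|\pa V^k\|_{L^1L^\infty}\leq\delta .
\end{equation}
Both solutions are then $O(\delta)$ in $L^\infty$. Lemmas \ref{lemenergy} and \ref{lemdata} give
\begin{equation}\label{Yk}
\begin{split}
\|Y^k\|_{L^\infty L^2}+\|Y^k\|_{L^2(\Sigma_{T'})}&\lesssim\lambda^{-s}c_k,\\
\|V^i\|_{L^\infty H^m}+\sum_{j\leq m}\|\pa^j_{t,x'}V^i\|_{L^2(\Sigma_{T'})}&\lesssim\lambda^{m-s}c_k,\qquad i=k-1,\,k .
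\end{split}
\end{equation}
We apply the Gagliardo--Nirenberg inequalities, recalling that $s>d/2$, and use the equation to express time derivatives. On $\Omega_{T'}$ we obtain
\begin{equation}\label{crude}
|Y^k|+\lambda^{-1}|\nabla Y^k|\leq C_M\lambda^{\frac d2-s},\qquad|\pa^jV^{k-1}|+|\pa^jV^k|\leq C_M\lambda^j\quad(j\leq n+1).
\end{equation}

Let $W^\pm=(U^k-U^{k-1})^\pm$, and evaluate the frames and the matrices $a$ at $U^k$. Subtracting the equations \eqref{divcurl} for $U^k$ and
$U^{k-1}$, we get
\begin{equation}\label{Weq}
|D^\pm_\alpha W^\pm_\beta-D^\pm_\beta W^\pm_\alpha|+|a^{\alpha\beta}D^\pm_\alpha W^\pm_\beta|\lesssim|Y^k|\,|\pa V^{k-1}| .
\end{equation}
Introduce the one-forms and the metrics
\[
Z^\pm=W^\pm_\alpha e^\alpha_\pm,\qquad g_\pm=a^{\alpha\beta}D^\pm_\alpha\otimes D^\pm_\beta,
\]
and take their components in the coordinates $(t,x',y)$. Then $(Z^+,Z^-)=\Xi\,Y^k$, where $\Xi$ is a smooth invertible matrix function of
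$(V^{k-1},V^k)$. Moreover \eqref{Weq} becomes
\[
|dZ^\pm|+|g_\pm^{\mu\nu}\pa_\mu Z^\pm_\nu|\lesssim|Y^k|\,\big(|\pa V^{k-1}|+|\pa V^k|\big).
\]
Hence $\mathcal N(Z^\pm)\lesssim\lambda^{-s}c_k$, by \eqref{boot} and \eqref{Yk}.

The metrics $g_\pm$ are smooth functions of $V^k$. At $V^k=0$ they are Lorentzian, with
\[
g_\pm^{00}=-(\bar c^\pm)^{-2}<0,\qquad g_\pm^{dd}=1-(\bar v^\pm/\bar c^\pm)^2\neq0 .
\]
So corollary \ref{corohalf} applies. With $\Lambda=2\lambda^{1+\epsilon}$ and \eqref{crude}, it gives
\[
\|\nabla Z^\pm\|_{L^pL^\infty}\leq C_M\big(\lambda^{(1+\epsilon)s(p)-s}\log(2\lambda)+\lambda^{1+\frac d2-\frac1p-s}+\lambda^{1-n\epsilon}\big)
\leq C_M\lambda^{-\beta}.
\]
Here, by \eqref{param}, $\beta$ is a fixed number in $(0,s-d/2)$.

Differentiating $Y^k=\Xi^{-1}(Z^+,Z^-)$, and using the equation for $\pa_tY^k$, we find
\[
|\pa Y^k|\lesssim|\nabla Z^+|+|\nabla Z^-|+|Y^k|\,\big(|\pa V^{k-1}|+|\pa Y^k|\big).
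\]
The last term is absorbed, since $|Y^k|\lesssim\delta$. We conclude that
\begin{equation}\label{step}
\|\pa Y^k\|_{L^pL^\infty}\leq C_M2^{-\beta k}\big(1+\|\pa V^{k-1}\|_{L^pL^\infty}\big).
\end{equation}

\paragraph{A uniform time of existence}
With the constant of \eqref{step}, set
\[
L_k=\prod_{j=0}^k(1+C_M2^{-\beta j})\leq L_\infty<\infty,\qquad L_{-1}=1 .
\]
Choose $T\leq1$ such that $T^{1-1/p}L_\infty\leq\delta/2$. We show by induction that $V^k$ exists on $[0,T]$ and satisfies
$1+\|\pa V^k\|_{L^pL^\infty}\leq L_k$. This is clear for $k=-1$.

Assume it for $k-1$. On any interval $[0,T']\subset[0,T]$ on which $V^k$ exists and satisfies \eqref{boot}, estimate \eqref{step} gives
$1+\|\pa V^k\|_{L^pL^\infty}\leq L_k$. By H\"older's inequality, \eqref{boot} then holds with $\delta/2$ in place of $\delta$. By continuity,
\eqref{boot} therefore holds as long as $V^k$ exists in $[0,T]$. Finally $V^k$ stays small and $\pa V^k$ stays bounded by \eqref{crude}, so $V^k$ exists
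up to time $T$.

\paragraph{Convergence}
By \eqref{Yk} and \eqref{sum}, $V^k$ converges to some $V$ in $C([0,T],H^s)$, and its trace converges in $H^s(\Sigma_T)$. More precisely,
\begin{equation}\label{tail}
\|V-V^k\|_{L^\infty H^s}^2\lesssim\sum_{j>k}c_j^2,\qquad\|V-V^k\|_{L^\infty L^2}\lesssim2^{-sk}c_k .
\end{equation}
The convergence is in particular uniform. By \eqref{step}, $\pa V^k\to\pa V$ in $L^pL^\infty$, and by \eqref{hk}, $h^k\to h$ in $L^2$. We can thus pass
to the limit in \eqref{sys}, in \eqref{divcurl} and in the identities $d\sigma=d\omega^\pm=0$.\qed

\subsection{Proof of theorem \ref{thplanar}}\label{secend}
\paragraph{Existence}
Apply proposition \ref{propmain} with $h=0$. The forms $\sigma(U)$ and $\omega^\pm$ are continuous and closed. They have $C^1$ primitives $\psi$ and
$\varphi^\pm$, which we normalize by
\[
\psi|_{t=0}=\psi_0,\qquad\varphi^\pm|_{t=0}=\Phi_0^\pm(x',\psi_0\pm y).
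\]
Since $d\psi$ is small, the maps $\kappa^\pm$ of \eqref{hodo} are bi-Lipschitz $C^1$ diffeomorphisms onto the two sides of
$\Gamma=\{x_d=\psi(t,x',0)\}$. They preserve time.

Put $\Phi^\pm=\varphi^\pm\circ(\kappa^\pm)^{-1}$. Then $(\pa\Phi^\pm)\circ\kappa^\pm=U^\pm$, so that $\pa^2\Phi^\pm\in L^pL^\infty$, and \eqref{divcurl}
gives \eqref{flow} on each side. Since $\varphi^+-\varphi^-=(\bar v^++\bar v^-)y$, the potential is continuous across $\Gamma$. The boundary condition
$V_1=0$ is \eqref{RH}, and \eqref{Lax} holds because $U$ is close to $\bar U$. Finally, $d\psi=\sigma(U)$ has a trace in $H^s(\Sigma_T)$, so $\Gamma$ is
of class $H^{s+1}$.

\paragraph{Uniqueness}
Any shock solution in the class of the theorem is transformed by \eqref{hodo} into a solution of \eqref{sys} with the same data. By the remark following
lemma \ref{lemenergy}, this solution is $V$. It determines $\psi$ and $\Phi^\pm$.

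\paragraph{Continuous dependence}
Let $V'$ be the solution associated with other data, with envelope $(c'_k)$, and let these data converge to those of $V$. Then $(c_k')\to(c_k)$ in
$\ell^2$. For each $k$, the regularized initial values converge in $L^2$, by \eqref{psi0}. With \eqref{indiff}, this shows that $V'_{in}\to V_{in}$ in
$L^2$. Hence $V'\to V$ in $L^\infty L^2$, by \eqref{diff}.

Fix $k$. By \eqref{tail} and \eqref{Yk}, the upper limits of the norms of $V'^k-V^k$ in $L^\infty L^2$ and in $L^\infty H^m$ are $O(2^{-sk}c_k)$ and
$O(2^{(m-s)k}c_k)$ respectively. By interpolation and \eqref{tail},
\[
\limsup\|V'-V\|^2_{L^\infty H^s}\lesssim\sum_{j\geq k}c_j^2 .
\]
We let $k\to\infty$.\qed

\section{Compact fronts}\label{seccompact}
We now prove theorem \ref{thcompact}. The problem is invariant under rigid motions and under the Galilean transformations
\[
\Phi\mapsto\Phi(t,x+bt)-b\cdot x-\tfrac12|b|^2t .
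\]
These preserve the norms $L^p_tL^\infty_x$. Given a point of the front, we may therefore assume that it is the origin, that $\Phi$ vanishes there, and that
the two states at this point are those of a planar shock \eqref{planar}. The coordinates \eqref{hodo} are then defined near this point. The compatibility
assumption of the theorem means that, for each point of $\Gamma_0$, \eqref{compa} holds near $x'=0$ with $h=0$.

\paragraph{Local uniqueness}
Two shock solutions with the same Cauchy data at time $t_0$ near $x_0$ coincide near $(t_0,x_0)$ for $t\geq t_0$. If $x_0$ lies on the front, both are
transformed by \eqref{hodo} into local solutions of \eqref{sys}, and we use the remark following lemma \ref{lemenergy}. Otherwise we use the same energy
estimate for the symmetric system $B^\alpha\pa_\alpha U=0$, with no boundary.

\paragraph{Local existence}
Near a point of $\Gamma_0$, write the data in the form \eqref{data}. The functions $\phi_0^\pm$, $\nabla\phi_0^\pm$ and $\phi_1^\pm$ are continuous and
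vanish at the origin. Multiply $\phi_0^\pm$ and $\phi_1^\pm$ by a cutoff $\chi(x/r)$ equal to $1$ near the origin. For $r$ small, the truncated data satisfy
\eqref{size} for some $M$.

Let $V_{in}$ derive from the truncated data. For $j<s-1/2$, the traces $\mathcal P_j(V_{in})|_{y=0}$ belong to $H^{s-j-1/2}(\R^{d-1})$ and vanish near
$x'=0$. By the trace theorem, and a cutoff in $x'$, there is $h\in H^s(\Sigma)$ which satisfies \eqref{compa} and vanishes for $x'$ near $0$. We apply
proposition \ref{propmain}, and reconstruct the potentials as in section \ref{secend}. Near the origin the data are the given ones and $h=0$. There we have
obtained a shock solution with the required regularity.

Near a point outside $\Gamma_0$, we truncate the data in the same way around a constant state. The resulting Cauchy problem is solved by \cite{Tat3}, or by
the proof of proposition \ref{propmain} with the boundary removed. Outside a large ball we take the constant state.

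\paragraph{Gluing}
Cover a large closed ball by finitely many open balls, the closure of each being contained in the initial domain of one of these local solutions. By local
uniqueness and compactness, for $T$ small these solutions and the constant state agree on all overlaps for $0\leq t\leq T$. They define the desired solution.

Consider finally two solutions which are constant outside a compact set. The set of times up to which they agree is closed by continuity, and open by local
uniqueness and compactness. They are therefore equal.\qed

\appendix
\section{Remarks on the exponents}
The power of $\theta$ in lemma \ref{lemtrace} cannot be improved, even for the Minkowski metric. Take nonzero test functions $\chi,\chi_1,\chi_2$ with
$\chi_2(0)=1$, and consider the glancing packet
\[
w=\theta^{-1}\chi(t/\theta)\,\chi_1(x_1-t,x_2,\dots,x_{d-1})\,\chi_2(y/\theta^2)\cos\lambda(x_1-t).
\]
Then $\|\pa^jw\|_{L^\infty L^2}\lesssim\lambda^j$ and
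\[
\|(\pa_t^2-\Delta)w\|_{L^1L^2}\lesssim\theta\,(\lambda\theta^{-1}+\theta^{-4})\lesssim\lambda,
\]
while $\|w\|_{L^2(\Sigma)}$ is comparable to $\theta^{-1/2}$ for large $\lambda$. The number $\lambda^{1/3}$ of time intervals is thus dictated twice in our
argument: by the roughness of the metric, and by the glancing rays.

For quasilinear wave equations without boundary, Smith and Tataru \cite{ST} reach $s>7/4$ if $d=2$ and $s>2$ if $d=3$. We do not know whether this is possible
in the presence of a shock. Since the lossless Strichartz estimates can fail near a convex boundary \cite{Iva}, the answer may depend on the curvature of the
front.

Irrotationality is used in an essential way, through the term $dZ$ in corollary \ref{corohalf}. For the full Euler equations a curved shock creates vorticity,
which is transported and does not disperse. Our results say nothing about that case.

\end{document}
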